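# The rough CIR process has a non-Brownian filtration and a perfect memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rough Cox–Ingersoll–Ross (CIR) process is the variance process of the rough Heston model. We prove that it cannot be constructed on any Brownian filtration, of any dimension. The same holds for all fractional Volterra equations on $[0,\infty)$ whose diffusion coefficient behaves like a power below the Mytnik–Salisbury threshold. This strengthens the recent pathwise non-uniqueness theorems. It follows from a general fact: in a Brownian filtration, the running minimum of a continuous martingale is a singular function.

We also prove that the rough CIR path on any time window containing a zero determines its entire past. Hence the stationary process is not strongly mixing, and both of its drift parameters can be read off exactly from one such window. Finally, we find the Lebesgue decomposition of the laws with different drifts and construct efficient drift estimators, with no boundary assumption.

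## 1. Introduction

Fix $\alpha\in(\frac12,1)$ and put
$$H=\alpha-\tfrac12,\qquad K(t)=\frac{t^{\alpha-1}}{\Gamma(\alpha)},\qquad L(t)=\frac{t^{-\alpha}}{\Gamma(1-\alpha)},\qquad \ell=-L' .$$
Then $K*L=1$. We study the equation
$$X_t=x_0+\int_0^tK(t-s)\mu(X_s)\,ds+\int_0^tK(t-s)\,dM_s,\qquad d\langle M\rangle_t=g(X_t)^2dt. \tag{1}$$
A *solution* on a filtered space is a nonnegative continuous adapted process $X$ together with a continuous local martingale $M$, with $M_0=0$, that satisfy (1). This includes the usual formulation $dM=g(X)\,dB$. The *rough CIR process* [ER] is the case
$$\mu(x)=b+\beta x,\qquad g(x)=\sigma\sqrt x .$$

### 1.1 Known results

The rough CIR equation has a weak solution, unique in law [ALP, Theorem 6.1]. For $\beta<0$ its time shifts converge weakly to a stationary process [FJ].

**Ergodic theory and inference.** Ben Alaya, Friesen and Kremer [BFK] showed that values at widely separated times are asymptotically independent, and deduced a law of large numbers. They proved asymptotic normality of a maximum likelihood estimator of $(b,\beta)$, assuming that $X$ has bounded negative moments. They left open whether this assumption holds, and whether the laws with different drifts are locally equivalent.

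Friesen, Gerhold and Wiedermann [FGW] and Bourdon and Jeannin [BJ] then showed that $\mathbb P(X_t=0)>0$. So the assumption fails for every rough CIR process. It is also shown in [FGW] that an affine Girsanov transformation cannot change $b$.

**Pathwise uniqueness.** Mytnik and Salisbury [MS] proved pathwise uniqueness when the drift is deterministic and $g$ is Hölder of order $\gamma>1/(2\alpha)$. Neuman [N] and Huber [H1] recently proved that it fails for the rough CIR process. Failure for $g(x)=\sigma x^\gamma$ was then proved by Xiong and Zheng [XZ] for $0<\gamma<1/(2\alpha)$ and linear drift. Huber [H2] proved it for $\frac12\le\gamma<1/(2\alpha)$ and Lipschitz drift, and also treated other kernels.

These results concern the Brownian motion that drives the equation. They leave open whether the process can be built from some *other* Brownian motion. That is a different question. Tanaka's and Tsirelson's equations have no strong solution, yet their solutions generate Brownian filtrations [ES].

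### 1.2 New results

A *Brownian filtration* is the usual augmentation of $\sigma(\xi)\vee\sigma(W_s:s\le t)$. Here $W$ is a finite or countable family of independent Brownian motions, and $\xi$ is any random element independent of $W$.

**Theorem 1.** *Let $\mu,g:[0,\infty)\to\mathbb R$ be continuous and of at most linear growth. Assume that*

* *$x_0\ge0$, $\mu(0)\ge0$ and $x_0+\mu(0)>0$;*
* *$g>0$ on $(0,\infty)$, and $g(x)\ge cx^\gamma$ on $[0,1]$ for some $c>0$ and $0<\gamma<1/(2\alpha)$.*

*Then (1) has no solution on any Brownian filtration, on any interval $[0,T]$ with $T>0$.*

The theorem has the following consequences.

* There is no strong solution. By the Yamada–Watanabe theorem [Ku], pathwise uniqueness fails whenever a weak solution exists. This recovers the non-uniqueness results quoted above for the fractional kernel.
* The filtration of the rough CIR process is not Brownian. Nor can it be immersed in a Brownian filtration, that is, embedded so that its martingales remain martingales.
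* Space–time white noise does not help, since it generates a Brownian filtration.
* Jumps do not help. In the filtration of a Lévy process, continuous local martingales are integrals against the Brownian part, so the jump part can be put into $\xi$.

By [MS], the threshold $1/(2\alpha)$ cannot be raised. The obstruction behind Theorem 1 is the following general result.

**Theorem 2.** *Let $M$ be a continuous local martingale in a Brownian filtration. Almost surely:*

*(a) the function $t\mapsto\min_{s\le t}M_s$ has derivative zero at Lebesgue-almost every $t$;*

*(b) $\displaystyle\limsup_{s\uparrow t}\frac{M_t-M_s}{t-s}\ge0$ for Lebesgue-almost every $t$.*

In the remaining results $X$ is a rough CIR process with $b,\sigma>0$ and $\beta<0$. It is of one of two kinds:

* *started* at $x_0\ge0$, with time set $\mathbb T=[0,\infty)$ and the convention $X_v=x_0$ for $v<0$;
* *stationary*, with $\mathbb T=\mathbb R$ and marginal law $\pi$.

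Write $\mathcal Z=\{t\in\mathbb T:X_t=0\}$ and $\tau=\inf\{t\ge0:X_t=0\}$. Lebesgue measure is denoted by $|\cdot|$.

**Theorem 3 (the zero set).** *Almost surely, $\mathcal Z$ is unbounded above, and $|\mathcal Z\cap I|>0$ for every open interval $I\subset\mathbb T$ that meets $\mathcal Z$. For the process started at $x_0>0$, the law of $\tau$ has no atoms.*

**Theorem 4 (perfect memory).** *Let $a<\bar a$. There is a Borel map $\Phi:C[a,\bar a]\to\mathbb R\times C(-\infty,a]$, depending only on $\alpha,a,\bar a$, with the following property. For every rough CIR process with $a\in\mathbb T$,*
$$\Phi\big(X|_{[a,\bar a]}\big)=\big(b,\;X|_{(-\infty,a]}\big)\qquad\text{a.s. on }\{\mathcal Z\cap(a,\bar a)\ne\emptyset\}.$$

**Corollary 5.**

*(a) For the stationary process and every $T$, the $\sigma$-fields $\sigma(X_u:u\ge T)$ and $\sigma(X_u:u\in\mathbb R)$ agree up to null sets. The process is not strongly mixing in Rosenblatt's sense.*

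*(b) For the stationary process, $(b,\beta)$ is a Borel function of $X|_{[a,\bar a]}$ on the event $\{\mathcal Z\cap(a,\bar a)\neq\emptyset\}$. This event has probability at least $\pi(\{0\})>0$, however short the window.*

*(c) For every $T\ge0$, the laws of $(X_u)_{u\ge T}$ for different initial values are mutually singular, and they are singular to the stationary law. On every window $[T,T+\varepsilon]$, the total variation distance between a started law and the stationary law is at least $\pi(\{0\})$.*

So the asymptotic independence of [BFK] cannot be upgraded to strong mixing, or to convergence in total variation on path space.

For inference we take $x_0>0$, $\sigma$ and $\alpha$ as known, as in [BFK]. Let $\mathbb P^T_{b,\beta}$ be the law of the started process on $C[0,T]$. The process $Z=L*(X-x_0)$ is observable and equals $bt+\beta\int_0^tX_u\,du+M_t$. Estimators are set to $0$ when a denominator vanishes.

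**Theorem 6 (continuous observation).**

*(a) If $b=b'$, then $\mathbb P^T_{b,\beta}$ and $\mathbb P^T_{b',\beta'}$ are equivalent. If $b\ne b'$, they are equivalent on $\{\tau>T\}$ and mutually singular on $\{\tau\le T\}$.*

*(b) Define*
$$\hat b_T=\frac{\int_0^T1_{\{X_t=0\}}\,dZ_t}{|\mathcal Z\cap[0,T]|},\qquad \hat\beta_T=\frac{Z_T-\hat b_TT}{\int_0^TX_t\,dt}.$$
*Almost surely $\hat b_T=b$ for all $T>\tau$. Moreover $\sqrt T(\hat\beta_T-\beta)\Rightarrow\mathcal N(0,\sigma^2|\beta|/b)$. This is the Hájek–Le Cam efficient limit, even when $b$ is known.*

Now suppose that $X$ is observed only at multiples of $\Delta$. Let $h$ be an integer multiple of $\Delta$, and put
$$t_i=ih,\qquad T=nh,\qquad w_i=1_{\{X_{t_i}=0\}},\qquad \hat Z_t=\int_0^tL(t-u)\big(X_{\Delta\lfloor u/\Delta\rfloor}-x_0\big)du,$$
$$\tilde b=\frac{\sum_{i<n}w_i(\hat Z_{t_{i+1}}-\hat Z_{t_i})}{h\sum_{i<n}w_i},\qquad\tilde\beta=\frac{\hat Z_T-\tilde bT}{h\sum_{i<n}X_{t_i}}.$$

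**Theorem 7 (discrete observation).**

*(a) If $T\to\infty$, $\sqrt T\,h^H\to0$ and $n(\Delta/T)^H\to0$, then $\sqrt T(\tilde b-b)\to0$ in probability and $\sqrt T(\tilde\beta-\beta)\Rightarrow\mathcal N(0,\sigma^2|\beta|/b)$.*

*(b) If $T$ is fixed, $h\to0$ and $\Delta^H=O(h^{1+H/2})$, then $\tilde b-b=O_{\mathbb P}(h^{H/2})$ on $\{\tau<T\}$.*

The sampling conditions in (a) are those of [BFK, Theorem 3.4].

### 1.3 Sources of the ideas

Comparing a process with a slightly decorrelated copy is Tsirelson's method [T]. Warren [W] applied it to sticky Brownian motion, and Theorem 2 turns his obstruction into a statement about arbitrary martingales. The new observation is that the martingale in (1) violates Theorem 2(b).

The power weights in Sections 3 and 4 are modelled on the singular solutions of the Riccati equation in [FGW, BJ, N]. The process $Z$ is the one used in [BFK].

## 2. Proof of Theorem 2

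**Part (a).** By localisation we may assume that $M_0=0$ and $M$ is bounded. By martingale representation, $M=\int\langle\phi,dW\rangle$ for a predictable process $\phi$. Put
$$\Lambda_t=-\min_{s\le t}M_s,\qquad R=M+\Lambda\ge0 .$$
The measure $d\Lambda$ is carried by $\{R=0\}$. Write its Lebesgue decomposition as $\Lambda=\Lambda^{\rm ac}+\Lambda^{\rm sg}$. Here $\Lambda^{\rm ac}_t=\int_0^t\lambda_u\,du$ with $\lambda_u=\liminf_n n(\Lambda_u-\Lambda_{(u-1/n)^+})$, so both parts are continuous and adapted. We must show that $\Lambda^{\rm ac}=0$.

Let $\tilde W$ be an independent copy of $W$. For $\rho\in(0,1)$ put $W'=\rho W+\sqrt{1-\rho^2}\,\tilde W$. For $F=F(\xi,W)$ write $F'=F(\xi,W')$. The triples $(\xi,W,W')$ and $(\xi,W',W)$ have the same law, and
$$F'\to F\ \text{ in }L^1\text{ as }\rho\uparrow1,\quad\text{for every integrable }F. \tag{2}$$
To see (2), approximate $F$ in $L^1$ by bounded functions that are measurable in $\xi$ and continuous in finitely many values of $W$. In the joint filtration, $M$ and $M'$ are martingales and $d\langle M,M'\rangle\le\rho|\phi||\phi'|\,dt$.

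*Step 1.* We claim that for $s<t$ and $A\in\mathcal F_s$,
$$\mathbb E\big[1_A(R_t\wedge R_t'-R_s\wedge R_s')\big]\le\mathbb E\Big[1_A\int_s^t\big(1_{\{R'_u>0\}}d\Lambda_u+1_{\{R_u>0\}}d\Lambda'_u\big)\Big]. \tag{3}$$
The point is that the set $\{R=R'=0\}$ does not contribute to the right side.

Let $p=1/(1+\rho)\in(\frac12,1)$ and $\delta\in(0,1)$. Define
$$U^1=R+\delta,\qquad U^2=R'+\delta,\qquad U^3=\delta^{1/2-p}(U^1U^2)^p,\qquad f^\delta=U^1\wedge U^2\wedge U^3 .$$
Put $y=|\phi|/U^1$ and $z=|\phi'|/U^2$. Since $p\rho=1-p$, the second-order term in Itô's formula for $U^3$ has density at most
$$U^3\Big(-\frac{p(1-p)}2(y^2+z^2)+p^2\rho\,yz\Big)=-\frac{p(1-p)}2\,U^3(y-z)^2\le0 .$$
Two applications of Tanaka's formula give $df^\delta=\sum_i1_{\{\iota=i\}}dU^i$ minus an increasing term. Here $\iota$ is a predictable index at which the minimum is attained. Hence $f^\delta-\int(k\,d\Lambda+\bar k\,d\Lambda')$ is a local supermartingale, where
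$$k=1_{\{\iota=1\}}+1_{\{\iota=3\}}\frac{pU^3}{U^1},\qquad \bar k=1_{\{\iota=2\}}+1_{\{\iota=3\}}\frac{pU^3}{U^2}.$$
Both coefficients lie in $[0,1]$. So the local supermartingale is bounded, and is a supermartingale.

When $R=R'=0$ we have $U^3=\delta^{p+1/2}<\delta$, so $\iota=3$ and $k=p\delta^{p-1/2}$. Since $d\Lambda$ is carried by $\{R=0\}$, it follows that
$$k\,d\Lambda\le\big(1_{\{R'>0\}}+\delta^{p-1/2}\big)d\Lambda .$$
The symmetric bound holds for $\bar k\,d\Lambda'$. As $\delta\downarrow0$, $f^\delta\to R\wedge R'$ boundedly: if $RR'>0$ then $U^3\to\infty$, and otherwise $0\le f^\delta\le\delta$. This proves (3).

*Step 2.* Let $\rho\uparrow1$. By (2), the left side of (3) tends to
$$\mathbb E[1_A(R_t-R_s)]=\mathbb E[1_A(\Lambda_t-\Lambda_s)].$$
Put $F=\Lambda^{\rm sg}_t-\Lambda^{\rm sg}_s$. By symmetry, the right side of (3) is at most
$$\mathbb E[1_A(F+F')]+2\int_0^t\mathbb E\big[1_{\{R'_u>0\}}\lambda_u\big]du .$$
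For each fixed $u$, apply (2) to $1_{\{R_u>0\}}$. By dominated convergence the last integral tends to $\mathbb E\int_0^t1_{\{R_u>0\}}\lambda_u\,du=0$. Therefore
$$\mathbb E[1_A(\Lambda_t-\Lambda_s)]\le2\,\mathbb E[1_A(\Lambda^{\rm sg}_t-\Lambda^{\rm sg}_s)].$$

So $\Lambda^{\rm sg}-\Lambda^{\rm ac}$ is a submartingale. It is continuous and of finite variation, so by the Doob–Meyer decomposition it is nondecreasing. Thus $d\Lambda^{\rm ac}\le d\Lambda^{\rm sg}$. These measures are mutually singular, so $\Lambda^{\rm ac}=0$.

**Part (b).** Suppose the upper limit is negative at $t$. Then there are a rational $q\in(0,t)$ and $c>0$ such that $M_s\ge M_t+c(t-s)$ on $[q,t]$. The function $m_q(s)=\min_{[q,s]}M$ then satisfies $m_q(s)\ge m_q(t)+c(t-s)$ on $[q,t]$, so it does not have derivative zero at $t$. By (a), applied to the countably many local martingales $M-M_{\cdot\wedge q}$, such times $t$ form a null set. ∎

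## 3. Proof of Theorem 1

Let $(X,M)$ be a solution on an arbitrary filtered space. Convolving (1) with $L$ and using the stochastic Fubini theorem gives
$$(L*X)(t)=\int_0^t\big(x_0L(u)+\mu(X_u)\big)du+M_t. \tag{4}$$

**Lemma 8.** *For $p\in(0,1)$ there is $C_p<\infty$ with the following property. If $x\ge0$ is continuous on $[0,s]$ and $t^*>s$, then*
$$-\int_0^s(t^*-u)^{-p}\,d(L*x)(u)\le C_p\int_0^s(t^*-u)^{-p-\alpha}x_u\,du .$$
*The left side is defined by integration by parts.*

*Proof.* Let $v(u)=(t^*-u)^{-p}$. By Fubini's theorem,
$$\int_0^sv\,d(L*x)=\int_0^sx_u\Big[v(s)L(s-u)-\int_u^sv'(w)L(w-u)\,dw\Big]du .$$
Integrating by parts once more, the bracket equals
$$v(u)L(s-u)-\int_u^s\big(v(w)-v(u)\big)\ell(w-u)\,dw .$$
Drop the first term and extend the integral up to $t^*$. By scaling, the bracket is at least $-C_p(t^*-u)^{-p-\alpha}$, where $C_p=\int_0^1((1-z)^{-p}-1)\ell(z)\,dz<\infty$. ∎

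**Lemma 9.** *Under the hypotheses of Theorem 1, for every $t\in(0,T]$ the variable*
$$\Xi_t=\int_0^t(t-u)^{-1-\alpha}X_u\,du$$
*is finite with positive probability.*

*Proof.* Increasing $\gamma$ if necessary, assume $\frac12<\gamma<\frac1{2\alpha}$. Choose $p\in(\alpha\gamma+\frac12,1)$. Then
$$\kappa:=\frac{2p-1-\alpha}{2\gamma-1}>\alpha .$$
For $\varepsilon\in(0,1)$ put $r_u=t+\varepsilon-u$ and $v_u=r_u^{-p}$. For $n>x_0$ let $\zeta_n$ be the hitting time of $n$ by $X$. The stochastic exponential of $-\int v\,dM$, stopped at $t\wedge\zeta_n$, is a martingale, because the stopped bracket is bounded. Let $\mathbb Q$ be the measure with this density.

Under $\mathbb Q$, the process $\hat M=M+\int vg(X)^2du$ is a martingale up to $t\wedge\zeta_n$. The added drift pushes $X$ down. So for $s\le t\wedge\zeta_n$,
$$0\le X_s\le x_0+\int_0^sK(s-u)\mu(X_u)\,du+\int_0^sK(s-u)\,d\hat M_u .$$

Fix $m>1/H$. For a continuous local martingale $N$ with $d\langle N\rangle=\psi^2du$ and $s_0\le t$, the standard factorisation method gives
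$$\mathbb E\sup_{s\le s_0}\Big|\int_0^sK(s-u)\,dN_u\Big|^m\le C\int_0^{s_0}\mathbb E|\psi_u|^m\,du .$$
(Write $K$ as the convolution of the fractional kernels of orders $\eta$ and $\alpha-\eta$, where $1/m<\eta<H$. Then use the Hölder, Burkholder–Davis–Gundy and Young inequalities.)

Linear growth and Gronwall's lemma now bound $\mathbb E_{\mathbb Q}\sup_{s\le t\wedge\zeta_n}X_s^m$ uniformly in $n$ and $\varepsilon$. So we may fix $n$ such that $\mathbb Q(\zeta_n>t)\ge\frac12$ for every $\varepsilon$. The constants below do not depend on $\varepsilon$.

On $[0,n]$ we have $\frac12g(x)^2\ge c_1x^{2\gamma}$ for some $c_1>0$. By (4) and Lemma 8, on $\{\zeta_n>t\}$,
$$\begin{aligned}\log\frac{d\mathbb Q}{d\mathbb P}&=-\int_0^tv\,d(L*X)+\int_0^tv_u\big(x_0L(u)+\mu(X_u)\big)du-\frac12\int_0^tv_u^2g(X_u)^2du\\&\le C+\int_0^t\big(C_pr_u^{-p-\alpha}X_u-c_1r_u^{-2p}X_u^{2\gamma}\big)du .\end{aligned}$$
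For $r\in(0,t+1]$ and $x\ge0$,
$$\big(C_pr^{-p-\alpha}+r^{-1-\alpha}\big)x-c_1r^{-2p}x^{2\gamma}\le C'r^{-1-\alpha}x-c_1r^{-2p}x^{2\gamma}\le C''r^{\kappa-1-\alpha}.$$
The last inequality holds because the middle expression is positive only when $x$ is at most a constant times $r^\kappa$. The bound is integrable in $r$, since $\kappa>\alpha$. Hence
$$\frac12\le\mathbb Q(\zeta_n>t)\le C\,\mathbb E\exp\Big(-\int_0^t(t+\varepsilon-u)^{-1-\alpha}X_u\,du\Big).$$
Letting $\varepsilon\downarrow0$ gives $\mathbb E e^{-\Xi_t}>0$. ∎

*Proof of Theorem 1.* Suppose $\Xi_t<\infty$. Then $X_t=0$ by continuity. Since $L$ is decreasing and $X\ge0$, as $s\uparrow t$ we have
$$(L*X)(t)-(L*X)(s)\le\int_s^tL(t-u)X_u\,du\le\frac{t-s}{\Gamma(1-\alpha)}\int_s^t\frac{X_u\,du}{(t-u)^{1+\alpha}}=o(t-s).$$
By (4),
$$\limsup_{s\uparrow t}\frac{M_t-M_s}{t-s}\le-x_0L(t)-\mu(0)<0 .$$
By Lemma 9 and Fubini's theorem, with positive probability this holds on a subset of $(0,T)$ of positive measure. By Theorem 2(b), the filtration is not Brownian. ∎

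## 4. The zero set of the rough CIR process

### 4.1 Preliminaries

We use two known facts [FJ; BFK, Proposition 2.1 and Theorem 2.4]. They hold for both started and stationary processes. For $m\ge1$ and $|t-s|\le1$,
$$\sup_t\mathbb EX_t^m<\infty,\qquad\mathbb E|X_t-X_s|^m\le C_m|t-s|^{mH}, \tag{5}$$
$$\frac1T\int_0^TX_t\,dt\to\frac b{|\beta|}\quad\text{in }L^2. \tag{6}$$
By (5), paths are locally Hölder of every order below $H$, and almost surely
$$\int_{-\infty}^0(1+|v|)^{-1-\alpha}X_v\,dv<\infty. \tag{7}$$

From now on $(\mathcal F_t)$ is the usual augmentation of the natural filtration. The past before time $s$ acts on the future through the input rate (compare [N, (2.3)])
$$j_s(u)=b+\int_{-\infty}^s\ell(u-v)X_v\,dv,\qquad u>s .$$
This function is decreasing in $u$. Define
$$J(s,t)=\int_s^tj_s(u)\,du=b(t-s)+\int_{-\infty}^s\big(L(s-v)-L(t-v)\big)X_v\,dv,\qquad Y_s(t)=\int_s^tL(t-u)X_u\,du .$$
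By (7), $J$ is finite and jointly continuous. For $s\le t$ in $\mathbb T$ we have
$$Y_s(t)=J(s,t)+\beta\int_s^tX_u\,du+M_t-M_s,\qquad d\langle M\rangle_t=\sigma^2X_t\,dt, \tag{8}$$
where $M-M_a$ is a continuous martingale on $[a,\infty)$ for each $a\in\mathbb T$.

To check (8), note that $Y_s(t)-J(s,t)+b(t-s)$ is the integral of $X$ against the kernel
$$L(t-v)1_{\{v<t\}}-L(s-v)1_{\{v<s\}} .$$
This kernel is integrable in $v$ and additive over adjacent intervals. For a started process, (8) with $s=0$ is (4), and additivity gives the general case.

For the stationary process, define the increments of $M$ by (8). For started processes we have
$$\mathbb E[\Psi(M_t-M_s)]=0,\qquad\mathbb E\Big[\Psi\Big((M_t-M_s)^2-\sigma^2\int_s^tX_u\,du\Big)\Big]=0$$
whenever $\Psi$ is a bounded continuous function of finitely many values of $X$ before time $s$. By (5) and the integrability of the kernel, these identities pass to the weak limit of the time shifts.

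Fix $a\in\mathbb T$ and put $\tilde M_s=M_s-M_a+\beta\int_a^sX_u\,du$. Subtracting two instances of (8) gives
$$J(s,t)=J(a,t)+\tilde M_s-\int_a^sL(t-v)X_v\,dv,\qquad a\le s\le t. \tag{9}$$
Since $\beta<0$, the process $s\mapsto J(s,t)$ is a nonnegative supermartingale.

The next lemma is a version, at stopping times, of the atom estimates in [FGW, BJ, N].

**Lemma 10.** *There is $C_0<\infty$ such that, for every $a\in\mathbb T$, every finite stopping time $S\ge a$ and every $r\in(0,1]$,*
$$\mathbb P(X_{S+r}=0\mid\mathcal F_S)\ge\exp\big(-C_0r^{-\alpha}J(S,S+r)\big).$$

*Proof.* Choose $A>0$ with $\sigma^2A^2/2=AC_\alpha+1$, where $C_\alpha$ comes from Lemma 8. For $\varepsilon>0$ put $v_u=A(S+r+\varepsilon-u)^{-\alpha}$. Let $\mathcal E$ be the stochastic exponential of $-\int_S^\cdot v\,dM$. By (8), Lemma 8 and $\beta<0$, for $s\in[S,S+r]$,
$$\log\mathcal E_s\le A\int_S^{S+r}(S+r-u)^{-\alpha}j_S(u)\,du-\int_S^s(S+r+\varepsilon-u)^{-2\alpha}X_u\,du .$$
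In the first integral one factor is increasing and the other is decreasing. By Chebyshev's integral inequality, the first term is at most $C_0r^{-\alpha}J(S,S+r)$ with $C_0=A/(1-\alpha)$.

So $\mathcal E$ is bounded by an $\mathcal F_S$-measurable variable, and $\mathbb E[\mathcal E_{S+r}\mid\mathcal F_S]=1$. Letting $\varepsilon\downarrow0$ gives
$$\mathbb E\Big[\exp\Big(-\int_S^{S+r}(S+r-u)^{-2\alpha}X_u\,du\Big)\,\Big|\,\mathcal F_S\Big]\ge\exp\big(-C_0r^{-\alpha}J(S,S+r)\big).$$
Since $2\alpha>1$, the integral is infinite unless $X_{S+r}=0$. ∎

**Lemma 11.** *Let $h\le1$, $t_i=ih$ and $S_n=n^{-1}\sum_{0\le i<n}1_{\{X_{t_i}=0\}}$. Then $1/S_n=O_{\mathbb P}(1)$ as $nh\to\infty$. In particular, $\mathcal Z$ is almost surely unbounded above.*

*Proof.* It suffices to average over the indices with $t_i\ge1$. Put $q_i=\mathbb P(X_{t_i}=0\mid\mathcal F_{t_i-1})$. The variables $1_{\{X_{t_i}=0\}}-q_i$ are bounded, and two of them are orthogonal when their times differ by at least $1$. So their average tends to $0$ in $L^2$.

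By Lemma 10 and Jensen's inequality, the average of the $q_i$ is at least $e^{-C_0\bar J}$, where $\bar J$ is the average of the $J(t_i-1,t_i)$. By (5), $\mathbb E\bar J$ is bounded. This proves the first claim. For the second, take $h=1$ and note that $S_n\to0$ when $\mathcal Z$ is bounded above. ∎

### 4.2 The approach to zero

The next lemma shows that $X$ can reach zero only by passing through states where the bound of Lemma 10 is of order one.

**Lemma 12.** *There is $\Theta<\infty$ with the following property. Let $a\in\mathbb T$ and $a<\bar a\le a+1$. Almost surely, for every zero $z\in(a,\bar a]$ there are $s\in[a,z)$ and $t\in(s,\bar a]$ with*
$$J(s,t)<\Theta(t-s)^\alpha .$$

*Proof.* For $a\le s<t$ put
$$N^t_s=\int_s^tK(t-u)j_s(u)\,du\ \ge\ K(t-s)J(s,t)>0. \tag{10}$$
By (8) and (9), for all $u\ge a$,
$$\int_a^{u\wedge s}L(u-v)X_v\,dv=J(a,u)+\tilde M_{u\wedge s}-J(s,u)1_{\{u>s\}} .$$
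Multiply by $K(t-u)$ and integrate over $u\in[a,t]$. For $t>s$ the left side becomes $\int_a^sX_v\,dv$, which does not depend on $t$. Differentiating in $t$ gives
$$N_s^t=N^t_a+\int_a^sK(t-u)\,d\tilde M_u .$$
Put $U^t_s=\int_a^sK(t-u)(N^t_u)^{-1}dM_u$. By Itô's formula,
$$\log\frac{N^t_s}{N^t_a}=U^t_s-\frac12\langle U^t\rangle_s+\beta\int_a^s\frac{K(t-u)X_u}{N_u^t}\,du. \tag{11}$$

Set
$$\theta=H/2,\qquad\eta=\theta^2/8,\qquad c_L=L(1)-L(2),\qquad\Theta=\frac{4\sigma^2}{c_L\eta}.$$
For $k\ge1$ let $h=2^{-k}(\bar a-a)$, and consider the $2^k$ grid points $t=a+h,a+2h,\dots,\bar a$. For each of them, the exponential martingale inequality gives
$$\mathbb P\big(U^t_{t-h}\le-\theta k/2,\ \langle U^t\rangle_{t-h}\le\eta k\big)\le e^{-k}. \tag{12}$$
Since $\sum_k2^ke^{-k}<\infty$, almost surely none of these events occurs for large $k$.

Fix such a path, and suppose the conclusion fails for a zero $z$. For each $k$, let $t$ be the grid point with $t-h<z\le t$. We show that the event in (12) occurs for all large $k$. Constants may depend on the path and on $z$, but not on $k$.

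*The bracket and the drift.* The interval $[a,t-h]$ is covered by the $k$ blocks
$$B_r=[t-2r,t-r]\cap[a,\infty),\qquad r=h,2h,\dots,2^{k-1}h .$$
For $v<u$ in $B_r$, monotonicity and convexity of $L$ give
$$L(u-v)-L(t-v)\ge L(r)-L(2r)=c_Lr^{-\alpha}.$$
So $J(u,t)\ge c_Lr^{-\alpha}A_u$, where $A_u=\int_{B_r\cap(-\infty,u]}X_v\,dv$. By assumption, also $J(u,t)\ge\Theta r^\alpha$. Hence
$$\int_{B_r}\frac{X_u\,du}{J(u,t)^2}\le\int_0^\infty\frac{4\,dA}{(\Theta r^\alpha+c_Lr^{-\alpha}A)^2}=\frac4{c_L\Theta}.$$
With (10), this gives $\langle U^t\rangle_{t-h}\le\eta k$. By (10) and the Cauchy–Schwarz inequality, the block $B_r$ contributes $O(r^{1/2})$ to the last integral in (11). That integral is therefore $O(1)$.

*The endpoints.* We have $N^t_a\ge b\int_0^{z-a}K(u)\,du>0$. Now let $s=t-h$. Since $X_z=0$, Hölder continuity gives $X_{s-w}\le C(h^\theta+w^\theta)$ for $w\in[0,1]$. Using (7) for the remote past, we get for $u\in(s,t]$
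$$j_s(u)\le C+C\int_0^\infty(u-s+w)^{-1-\alpha}(h^\theta+w^\theta)\,dw\le C'h^\theta L(u-s).$$
Since $K*L=1$, it follows that $N^t_{t-h}\le C'h^\theta$.

Inserting these bounds into (11) gives, for large $k$,
$$U^t_{t-h}\le-\theta k\log2+\eta k/2+O(1)\le-\theta k/2 .$$
So the event in (12) occurs for all large $k$, a contradiction. ∎

### 4.3 Proof of Theorem 3

Unboundedness of $\mathcal Z$ is part of Lemma 11.

Call a pair of rationals $s<t\le s+1$ in $\mathbb T$ *low* if $J(s,t)<\Theta(t-s)^\alpha$. Put $c_0=e^{-2C_0\Theta}$. On the event that $(s,t)$ is low, Lemma 10 and the maximal inequality for the supermartingale (9) give
$$\mathbb P\big(X_{(s+t)/2}=0\mid\mathcal F_s\big)\ge c_0,\qquad\mathbb P\Big(\sup_{u\in[s,t]}J(u,t)\ge\frac{2\Theta}{c_0}(t-s)^\alpha\,\Big|\,\mathcal F_s\Big)\le\frac{c_0}2. \tag{13}$$

Fix $a\in\mathbb T$ and let $S=\inf\{u\ge a:X_u=0\}$. This time is finite and predictable.

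*Step 1.* Put $\Theta'=4\Theta/c_0$. For $\delta\in(0,1)$ define
$$F_\delta=\{J(S,S+r)<\Theta'r^\alpha\text{ for some }r\in(0,\delta)\}\in\mathcal F_{S-}.$$
We show that $F_\delta$ holds almost surely on $\{X_a>0\}$.

Let $(s,t)$ be low, with $a\le s<S$ and $t-s<\delta$. Suppose the first event in (13) occurs and the second does not. Then $S\le(s+t)/2$, and $r=t-S$ shows that $F_\delta$ occurs. Thus $\mathbb P(F_\delta\mid\mathcal F_s)\ge c_0/2$ for such pairs.

Apply Lemma 12 to all rational intervals and use the continuity of $J$. On $\{X_a>0\}$, this gives low pairs $(s_n,t_n)$ with $s_n<S$ and $s_n,t_n\to S$. So the martingale $\mathbb P(F_\delta\mid\mathcal F_s)$ has a left limit of at least $c_0/2$ at $S$. Since $S$ is predictable, this left limit equals $\mathbb P(F_\delta\mid\mathcal F_{S-})=1_{F_\delta}$.

*Step 2.* Let $E_\delta=\{|\mathcal Z\cap(S,S+\delta)|>0\}$. By continuity, the number $r$ in $F_\delta$ can be taken rational. On $\{J(S,S+r)<\Theta'r^\alpha\}$, Lemma 10 gives
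$$\mathbb P(X_{S+u}=0\mid\mathcal F_S)\ge e^{-2C_0\Theta'}\qquad\text{for }u\in[r/2,r].$$
Averaging over $u$ shows that $\mathbb P(E_\delta\mid\mathcal F_S)\ge e^{-2C_0\Theta'}$ on $F_\delta$, hence on $\{X_a>0\}$.

Let $\delta\downarrow0$. The event $E=\bigcap_\delta E_\delta$ belongs to $\mathcal F_{S+}=\mathcal F_S$. So $1_E\ge e^{-2C_0\Theta'}$ on $\{X_a>0\}$, which means that $E$ holds almost surely there.

*Step 3.* By the Lebesgue density theorem and Fubini's theorem, for almost every $a$ the event $E$ also holds almost surely on $\{X_a=0\}$. Choose a countable dense set of such $a$. If an open interval $I\subset\mathbb T$ contains a zero $z$, pick one of these points $a\in I$ with $a<z$. Then $S\in I$, and so $|\mathcal Z\cap I|>0$.

*Step 4.* Let the process start at $x_0>0$ and fix $T>0$. Apply Lemma 12 with $\bar a=T$ and rational $a\uparrow T$. On $\{\tau=T\}$ we obtain low pairs with $s_n\to T$ and $t_n\le T$. By (13), $\mathbb P(\tau=T\mid\mathcal F_s)\le1-c_0$ at each $s=s_n$. But $\{\tau=T\}\in\mathcal F_{T-}$, so by Lévy's zero–one law this conditional probability tends to $1$ on $\{\tau=T\}$ as $s\uparrow T$. Hence $\mathbb P(\tau=T)=0$. ∎

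## 5. Perfect memory

The idea is that the noise vanishes on $\mathcal Z$, so the input $j_a$ can be observed there. This input is analytic and encodes the whole past.

*Proof of Theorem 4.* Let $h=2^{-n}(\bar a-a)$ and $t_i=a+ih$. Put
$$w^{(n)}(u)=1_{\{X_{t_i}\le h^{H/2}\}}\ \text{ for }u\in(t_i,t_{i+1}],\qquad G_n(t)=\int_a^tw^{(n)}(u)\,dY_a(u).$$
The variable $G_n(t)$ is a finite sum. It is a Borel function of $X|_{[a,\bar a]}$ that involves no parameter other than $\alpha$. By (8),
$$G_n(t)=\int_a^tw^{(n)}(u)\big(j_a(u)+\beta X_u\big)du+\int_a^tw^{(n)}\,dM .$$

Paths are Hölder of some order above $H/2$, so $w^{(n)}(u)\to1_{\{X_u=0\}}$ for every $u$. By (5), $\mathbb E[w^{(n)}(u)X_u]\le h^{H/2}+Ch^H$. The stochastic integrals therefore have summable variances, and they tend to $0$ almost surely. Hence, almost surely,
$$G(t):=\lim_nG_n(t)=\int_a^t1_{\{X_u=0\}}\,j_a(u)\,du\qquad\text{for all rational }t\in[a,\bar a]. \tag{14}$$

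Let $\mathcal D$ be the Borel set of triples $(b,x,y)$ such that:

* $b>0$;
* $x\in C(-\infty,a]$ is nonnegative and $\int_{-\infty}^a(1+|v|)^{-1-\alpha}x_v\,dv<\infty$;
* $y\in C[a,\bar a]$ vanishes on a set of positive measure.

Put $j^{b,x}(u)=b+\int_{-\infty}^a\ell(u-v)x_v\,dv$. We claim that the Borel map
$$(b,x,y)\mapsto\Big(y,\ \Big(\int_a^t1_{\{y_u=0\}}\,j^{b,x}(u)\,du\Big)_{t\in[a,\bar a]\text{ rational}}\Big) \tag{15}$$
is injective on $\mathcal D$.

The image determines $j^{b,x}$ almost everywhere on a set of positive measure. This function is analytic on $\{\operatorname{Re}u>a\}$, so it is determined on all of $(a,\infty)$. Its limit at infinity is $b$. Next, $\ell(r)=c\int_0^\infty e^{-\lambda r}\lambda^\alpha d\lambda$ for a constant $c>0$, so
$$j^{b,x}(a+r)-b=c\int_0^\infty e^{-\lambda r}\lambda^\alpha\Big(\int_0^\infty e^{-\lambda w}x_{a-w}\,dw\Big)d\lambda .$$
Uniqueness of Laplace transforms, used twice, determines $x$. This proves the claim.

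By the Lusin–Souslin theorem [Ke, §15.A], the map (15) has a Borel image and a Borel inverse. Define $\Phi(y)$ by applying this inverse to $(y,G(y))$ and keeping $(b,x)$. Where this is undefined, give $\Phi$ a fixed value.

By Theorem 3 and (7), the triple $(b,X|_{(-\infty,a]},X|_{[a,\bar a]})$ lies in $\mathcal D$ almost surely on $\{\mathcal Z\cap(a,\bar a)\ne\emptyset\}$. The theorem now follows from (14). ∎

*Proof of Corollary 5.* By Lemma 10 and (6), $0<\pi(\{0\})<1$.

(a) Almost surely, $(T,T+k)$ contains a zero for all large $k$. By Theorem 4, $X|_{(-\infty,T]}$ is then almost surely a measurable function of $X|_{[T,\infty)}$. In particular, $\{X_0=0\}$ belongs to $\sigma(X_u:u\ge T)$ up to null sets, for every $T$. So the strong mixing coefficient is at least $\pi(\{0\})(1-\pi(\{0\}))$ at every lag.

(b) Theorem 4 gives $b$ and the past. By Birkhoff's theorem and (6), $T^{-1}\int_{a-T}^aX_u\,du\to b/|\beta|$ almost surely, which gives $\beta$. The event contains $\{X_{(a+\bar a)/2}=0\}$, which has probability $\pi(\{0\})$.

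(c) A stationary path is almost surely not constant near $-\infty$. Indeed, if it were equal to $x$ there, then (8) would make $M$ affine there, with slope $-(b+\beta x)$. Its bracket would vanish, forcing both $x=0$ and $b+\beta x=0$. This contradicts $b>0$.

For a started process, the reconstructed past equals $x_0$ near $-\infty$. With the argument of (a), this gives the singularity statements. For the last claim, consider the event that the window has an interior zero and the reconstructed past is not constant near $-\infty$. It has probability $0$ for a started process, and at least $\pi(\{0\})$ for the stationary one. ∎

## 6. Inference

*Proof of Theorem 6.* (a) The two equivalence statements are Girsanov arguments.

Let $b=b'$, and let $D$ be the stochastic exponential of $\sigma^{-2}(\beta'-\beta)M$. Let $S=T\wedge\inf\{t:X_t\ge n\}$ and $d\mathbb Q_n=D_S\,d\mathbb P$. Under $\mathbb Q_n$, identity (8) holds up to time $S$ with $\beta'<0$ in place of $\beta$. Hence
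$$L(T)\,\mathbb E_{\mathbb Q_n}\int_0^SX_u\,du\le\mathbb E_{\mathbb Q_n}Y_0(S)\le J(0,T).$$
So the entropy
$$\mathbb E[D_S\log D_S]=\frac{(\beta'-\beta)^2}{2\sigma^2}\,\mathbb E_{\mathbb Q_n}\int_0^SX_u\,du$$
is bounded in $n$. Therefore $\mathbb ED_T=1$. By uniqueness in law, $d\mathbb P^T_{b,\beta'}/d\mathbb P^T_{b,\beta}=D_T>0$.

Let $b\ne b'$, and let $\tau_n$ be the exit time of $X$ from $(1/n,n)$. A Girsanov transformation with bounded integrand turns $(b,\beta)$ into $(b',\beta')$ up to time $\tau_n\wedge T$. The coefficients are Lipschitz on $[1/n,n]$. So up to that time, any solution agrees with the unique strong solution of an equation with globally Lipschitz coefficients [ALP, Theorem 3.3]. The transformed law thus agrees with $\mathbb P^T_{b',\beta'}$ on $\{\tau_n>T\}$. These events increase to $\{\tau>T\}$, which gives equivalence there.

On $\{\tau<T\}$, Theorem 4 provides one Borel function of the path that equals $b$ under the first law and $b'$ under the second. By Theorem 3, $\{\tau=T\}$ is null for both laws. This gives singularity on $\{\tau\le T\}$.

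(b) The martingale $\int1_{\{X=0\}}dM$ has zero bracket, so
$$\int_0^T1_{\{X_t=0\}}\,dZ_t=b\,|\mathcal Z\cap[0,T]| .$$
By Theorem 3, $\tau$ is finite and $|\mathcal Z\cap[0,T]|>0$ for $T>\tau$. For such $T$ we get $\hat b_T=b$ and $\hat\beta_T-\beta=M_T/\int_0^TX_t\,dt$. The limit law follows from (6) and the martingale central limit theorem.

Finally, by (a),
$$\log\frac{d\mathbb P^T_{b,\beta+u/\sqrt T}}{d\mathbb P^T_{b,\beta}}=\frac{uM_T}{\sigma^2\sqrt T}-\frac{u^2}{2\sigma^2T}\int_0^TX_t\,dt .$$
So the model with $b$ known is locally asymptotically normal, with Fisher information $b/(\sigma^2|\beta|)$. Up to $o_{\mathbb P}(1)$, $\sqrt T(\hat\beta_T-\beta)$ equals the normalised score divided by this information. This is the criterion for efficiency. ∎

*Proof of Theorem 7.* Let $w(u)=w_i$ on $(t_i,t_{i+1}]$. By (5), for $t\le T$ and $u\in(t_i,t_{i+1}]$,
$$\mathbb E|\hat Z_t-Z_t|\le C\Delta^HT^{1-\alpha},\qquad\mathbb E[w(u)X_u]\le\mathbb E|X_u-X_{t_i}|\le Ch^H .$$
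Let $S_n$ be as in Lemma 11. On $\{S_n>0\}$,
$$TS_n(\tilde b-b)=\beta\int_0^Tw(u)X_u\,du+\int_0^Tw\,dM+\sum_{i<n}w_i\big((\hat Z-Z)_{t_{i+1}}-(\hat Z-Z)_{t_i}\big).$$
The $L^1$ norm of the right side is at most
$$C\big(Th^H+(Th^H)^{1/2}+n\Delta^HT^{1-\alpha}\big). \tag{16}$$

(a) The assumptions make (16) of order $o(\sqrt T)$. By Lemma 11, $\sqrt T(\tilde b-b)\to0$ in probability. Next,
$$\Big(h\sum_{i<n}X_{t_i}\Big)(\tilde\beta-\beta)=M_T+(\hat Z_T-Z_T)+(b-\tilde b)T+\beta\Big(\int_0^TX_u\,du-h\sum_{i<n}X_{t_i}\Big).$$
The last bracket is $O(Th^H)$ in $L^1$. So all terms on the right other than $M_T$ are $o_{\mathbb P}(\sqrt T)$, and $T^{-1}h\sum_{i<n}X_{t_i}\to b/|\beta|$ in probability. The martingale central limit theorem completes the proof.

(b) Now (16) is $O(h^{H/2})$. We use [N, Proposition 2.2]: there is $\eta>0$ such that $\mathbb P(X_{u+r}>0\mid X_u=0)\le Cr^\eta$ for small $r$, uniformly for $u$ in a compact subset of $(0,\infty)$. It follows that
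$$\mathbb E\int_0^T1_{\{X_u=0,\ X_{h\lceil u/h\rceil}>0\}}\,du\to0 .$$
Hence $TS_n\ge|\mathcal Z\cap[0,T]|-o_{\mathbb P}(1)$. By Theorem 3, $|\mathcal Z\cap[0,T]|>0$ on $\{\tau<T\}$. ∎

## 7. Scope

We treat only the fractional kernel, and Theorem 1 does not cover the endpoint $\gamma=1/(2\alpha)$. The reconstruction in Theorem 4 uses analytic continuation, and we claim no stability under observation error. Corollary 5 does not decide whether the sampled sequence $(X_n)_{n\in\mathbb Z}$ is strongly mixing. We do not claim that the rate in Theorem 7(b) is optimal.
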